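# From parabolic Hilbert schemes of plane curves to the elliptic Hall algebra via cuspidal functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the weight polynomials of the parabolic Hilbert schemes of an arbitrary plane curve singularity, reduced or not, in terms of the elliptic Hall algebra. For the curve $x^m=y^n$, with no coprimality assumption, this determines the homology as a bigraded representation of $S_n$. We deduce that the localized equivariant homology is an explicit sum of minimally supported modules over the rational Cherednik algebra, and that the Oblomkov–Rasmussen–Shende conjecture holds for all torus links. The proofs rest on a vanishing theorem for functions on framed quiver representations over a finite field.

## 1. Introduction

### 1.1. Hilbert schemes on the curves $x^m=y^n$

Let $f\in\mathbb C[[x]][y]$ be monic of degree $n$, and let $R=\mathbb C[[x]][y]/(f)$. For a composition $\mu$ of $n$, the parabolic Hilbert scheme $\mathrm{PHilb}^\mu_j(f)$ parametrizes flags of ideals
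$$R\supset I^0\supset\dots\supset I^l=xI^0,\qquad \dim R/I^0=j,\qquad \dim I^{i-1}/I^i=\mu_i .$$
We omit $\mu$ when it equals $(1^n)$.

Take $f=y^n-x^m$, and let $U$ be the localized $\mathbb C^*$-equivariant homology of $\bigsqcup_j\mathrm{PHilb}_j(f)$. For coprime $m$ and $n$, Gorsky, Simental and Vazirani [GSV] identified $U$ with the simple module $L_{m/n}(\mathrm{triv})$ over the rational Cherednik algebra $H_{1,m/n}(S_n,\mathbb C^n)$. Garner and Kivinen [GK] constructed the action for all $m,n$. The resulting module was expected to have minimal support [GSV, §7.5]. We determine it completely.

Write $m=da$ and $n=db$ with $\gcd(a,b)=1$. Let $V_\lambda$ be the irreducible representation of $S_d$ labeled by $\lambda$.

**Theorem 1.1.** *For all $m,n\ge1$ we have*
$$U\cong\bigoplus_{\lambda\vdash d}L_{m/n}(b\lambda)^{\oplus\dim V_\lambda}.$$

Localization forgets the homological degree. Our second result recovers it, and is new also for coprime $m,n$. Let
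$$\mathsf F_{m,n}(X;z,w)=e_{(1^d)}[-MX^{a,b}]\cdot1$$
be the symmetric function defined by the elliptic Hall algebra with parameters $z,w$, in the notation of [KO]. For example, $\mathsf F_{n+1,n}=\nabla e_n$ and $\mathsf F_{n,n}=\nabla e_1^n$. Throughout the paper we put
$$w=1/(qz).$$

**Theorem 1.2.** *Let $f=y^n-x^m$ and $\delta=(mn-m-n+d)/2$. The odd homology of $\mathrm{PHilb}_j(f)$ vanishes, and the Springer action of $S_n$ has Frobenius character*
$$\sum_{i,j}q^iz^j\,\mathrm{Frob}\,H_{2i}(\mathrm{PHilb}_j(f))=\frac{w^{-\delta}}{(1-z)^d}\,\omega\mathsf F_{m,n}(X;z,w).$$

For the cusp $y^2=x^3$, the right side is $\big((1+qz^2)s_2+qz\,s_{11}\big)/(1-z)$.

We write $E(\cdot)$ for the Hodge–Deligne polynomial. For all varieties below it will be a polynomial in $q=E(\mathbb A^1)$. Let $C^{[j\le j+i]}$ be the variety of pairs of ideals $I\supset J\supset(x,y)I$ with $\dim R/I=j$ and $\dim I/J=i$. Oblomkov, Rasmussen and Shende [ORS] conjectured that
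$$\sum_{i,j}\mathsf a^iz^jq^{\binom i2}E\big(C^{[j\le j+i]}\big)\tag{1.1}$$
is the Poincaré series of the Khovanov–Rozansky homology of the link of the singularity, after a standard monomial regrading and normalization.

**Corollary 1.3.** *The Oblomkov–Rasmussen–Shende conjecture holds for the curve $x^m=y^n$, for all $m,n\ge1$ and in all $\mathsf a$-degrees.*

### 1.2. Arbitrary plane curves

These results follow from a formula that needs no torus action. For any monic $f$, set
$$Z_f=\sum_{\mu\vdash n}\sum_{j\ge0}z^jE(\mathrm{PHilb}_j^\mu(f))\,m_\mu,\qquad \overline Z_f=Z_f[X(1-z)].$$

We first describe one step of the Newton–Puiseux algorithm. Let $r=a/b>0$ be in lowest terms. Suppose that $f=f_0f_1$, where the roots of $f_0$ have valuation greater than $r$ and the roots of $f_1$ have valuation $r$. In $E_1=\mathbb C((x))[y]/(f_1)$ put $T=x^{-a}y^b$. By Hensel's lemma we can choose
$$y'\in\mathbb C[[x]][T]\quad\text{with}\quad (y')^b=T.\tag{1.2}$$
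There is a unique $\varpi\in E_1$ with $\varpi^b=x$ and $\varpi^ay'=y$. Let $g\in\mathbb C[[\varpi]][y']$ be the minimal polynomial of $y'$ over $\mathbb C((\varpi))$. If $d=\deg g$ and $l=\deg f_0$, then $n=l+bd$.

The elliptic Hall algebra assigns to each symmetric function $G$ an operator $G^{(r)}$ of slope $r$, see Section 2.2. Let $P_\lambda$ be the Macdonald polynomial with parameters $(qz,z)$.

**Theorem 1.4.** *For every monic $f$, each $E(\mathrm{PHilb}^\mu_j(f))$ is a polynomial in $q$. In the notation above,*
$$\overline Z_f=w^{-\gamma}\,\big(\overline Z_g\big)^{(r)}\cdot\overline Z_{f_0},\qquad \gamma=r\binom n2-r\binom l2+\frac{d(b-1)}2.\tag{1.3}$$
*Moreover, $\overline Z_{y^n}=P_{(n)}$.*

This determines every $Z_f$. Indeed, $Z_f$ is unchanged by translations of $y$, and it is multiplicative for factors that are coprime modulo $x$. Translate so that the roots sum to zero. If $f\ne y^n$ and $f$ has no such factorization, apply (1.3) with $r$ the least valuation of a root. Then either the degrees drop, or $g$ has two coprime factors modulo $\varpi$.

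### 1.3. Relation to other work

The Euler characteristic specialization of the conjecture of [ORS] is a theorem of Maulik [Mau]. The full conjecture was known for two-strand torus knots [ORS], and for $n=3$, $3\nmid m$, by Kivinen and Trinh [KTr]. On the link homology side we rely on Hogancamp–Mellit [HM] and Kim–Oh [KO].

Ma [Ma] and Boixeda Alvarez–Hameister–Ma [BHM] obtain $\mathsf F_{m,n}$ from Hodge filtrations on Cherednik modules. The latter paper also obtains it from the positive part of an affine Springer fiber. Passing from that space to Hilbert schemes of the curve is the subject of the Hilb-vs-Quot conjecture [KTr].

Formula (1.3) has the shape of the cabling recursion for DAHA superpolynomials [CD]. Cherednik [C] conjectured that these compute the zeta functions of plane curve singularities. At $w=1$ our series become ordinary orbital integrals, which Kivinen and Tsai [KTs] expressed through the elliptic Hall algebra. Some non-reduced curves were treated in [L]. Cabling for lattice counts is also the subject of the very recent preprint [O]. We have not been able to consult its text, and it may overlap with our results.

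Two borrowed ideas are central to our proof. Lemma 2.1 is the Maulik–Okounkov uniqueness argument for stable envelopes. Section 4 adapts the homogeneity arguments of Waldspurger and DeBacker [D] to pairs consisting of a matrix and a vector.

For other algebraic links we compute only the Hilbert scheme side of the conjecture of [ORS]. We do not prove purity of homology for general $f$.

### 1.4. Structure of the paper

We begin with algebra and reach the curves at the end. Section 2 introduces balanced symmetric functions, which are determined by their value at a single $z$. Section 3 proves the vanishing theorem. In Section 4 we use it to show that certain lattice counts are balanced. Section 5 proves Theorem 1.4 by comparing values at $z=1$ and $z=1/q$, and then deduces the other results.

## 2. Symmetric functions

### 2.1. Balanced functions

In this section $q>0$ is a real number, $z$ is a variable, and $r=a/b>0$. Let $\Lambda_n$ be the space of real symmetric functions of degree $n$, with the Hall inner product. We write $\overline Y=Y[X(1-z)]$.

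Let $\kappa(\lambda)$ be the sum of the contents (column minus row) of the boxes of $\lambda$. It increases in dominance order, and $\kappa(\lambda')=-\kappa(\lambda)$. The Macdonald polynomial
$$P_\lambda=P_\lambda(X;qz,z)=P_\lambda(X;w,1/z)$$
equals $m_\lambda$ plus lower terms. It tends to $s_\lambda$ both as $z\to0$ and as $z\to\infty$ [Mac, Ch. VI].

We call $Y=\sum_{\lambda\vdash n}\Gamma_\lambda P_\lambda$ **balanced** (for the slope $r$) if:

- its coefficients in the monomial basis are finite real combinations of rational powers of $z$;
- each $z^{r\kappa(\lambda)}\Gamma_\lambda$ is bounded as $z\to0^+$ and as $z\to+\infty$.

Balanced functions form a real vector space.

**Lemma 2.1.** *Let $Y\neq0$ be balanced, and let $\lambda$ be maximal with $\Gamma_\lambda\ne0$. Then the coefficient of $m_\lambda$ in $Y$ is $cz^{-r\kappa(\lambda)}$ with $c\neq0$. In particular, evaluation at any $z_0>0$ is injective on balanced functions.*

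*Proof.* This coefficient equals $\Gamma_\lambda$. So $z^{r\kappa(\lambda)}\Gamma_\lambda$ is a finite sum of powers of $z$ that is bounded at both ends, and hence is constant. ∎

**Lemma 2.2.** *Let $Z\in\Lambda_n\otimes\mathbb R(z)$ and $s\in\mathbb Q$. Suppose that $\overline Z$ has Laurent polynomial coefficients, and that for all $\mu\vdash n$*
$$\deg_z\langle Z[X(1-z)],h_\mu\rangle\le s-r\kappa(\mu),\qquad \deg_w\langle Z[X(1-w)],h_\mu\rangle\le n-s-r\kappa(\mu).$$
*Then $z^{-s}\overline Z$ is balanced.*

*Proof.* Write $Z=\sum\Gamma_\lambda B_\lambda$ with $B_\lambda=P_\lambda[X/(1-z)]$. Each $\Gamma_\lambda$ is a combination of the $\langle\overline Z,h_\mu\rangle$ with $\mu\ge\lambda$, and the coefficients are bounded at infinity. Hence $\deg_z\Gamma_\lambda\le s-r\kappa(\lambda)$.

Let $\iota$ exchange $z$ and $w$. Macdonald duality [Mac, VI (5.1)] gives $\iota B_\lambda=\beta_\lambda B_{\lambda'}$, where $\beta_\lambda=(-qz)^nQ_{\lambda'}/P_{\lambda'}$ is a scalar of degree $n$ in $z$. The previous argument, applied to $\iota Z$, gives
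$$\deg_z(\iota\Gamma_\lambda)+n\le n-s-r\kappa(\lambda').$$
This is the required bound at $z=0$. ∎

### 2.2. The elliptic Hall algebra

We follow Neguț [N], whose parameters $(q,t)$ are our $(w,1/z)$. The elliptic Hall algebra gives an algebra homomorphism $G\mapsto G^{(r)}$ from symmetric functions to operators on symmetric functions. It sends $p_d$ to the operator $p_d^{a/b}$ of [N], and we extend it linearly over the coefficients.

For an integer $r$ we have $G^{(r)}=\nabla^rG\nabla^{-r}$. Here $\nabla P_\lambda=\prod_{\square\in\lambda}\chi_\square\cdot P_\lambda$, with $\chi_\square=w^{\mathrm{col}-1}z^{\mathrm{row}-1}$.

**Proposition 2.3.** *Let $G\in\Lambda_d$. The matrix entries of $G^{(r)}$ in the monomial basis are Laurent polynomials in $z$ and $w$. Furthermore:*

*(a) The operator $z^{d(b-1)/2}G^{(r)}$ preserves balanced functions.*

*(b) At $w=1$, the operator $G^{(r)}$ is multiplication by $G^{(r)}\cdot1$.*

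*(c) At $z=1$ we have $p_d^{(r)}\cdot1=w^{\gamma}p_{bd}$, where $\gamma=r\binom{bd}2+d(b-1)/2$.*

*Proof.* We use the stable basis $s^r_\lambda$, see [N, §4] and [GN2]. It is unitriangular with respect to the Schur basis, with Laurent polynomial entries. Its defining degree bounds say that the coefficient of $P_\mu$ in $s_\lambda^r$ is $O(z^{r(\kappa(\lambda)-\kappa(\mu))})$ at $0$ and at $\infty$. Thus the functions $z^{-r\kappa(\lambda)}s^r_\lambda$ are balanced, and by Lemma 2.1 they span all balanced functions.

The main theorem of [N] states that
$$e_d^{(r)}s_\mu^r=\sum_\lambda(-1)^{\mathrm{ht}}\,s_\lambda^r\prod_{i=1}^d\prod_{j=1}^b\chi_{ij}^{\lfloor rj\rfloor-\lfloor r(j-1)\rfloor}.\tag{2.1}$$
Here $\lambda/\mu$ runs over vertical strips of $d$ ribbons of size $b$, and $\chi_{ij}$ is the weight of the $j$-th box of the $i$-th ribbon in order of increasing content. This gives the first assertion. The contents in a ribbon are consecutive, so the monomial in (2.1) has $z$-degree $-r(\kappa(\lambda)-\kappa(\mu))-d(b-1)/2$. This gives (a).

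Part (b) is known. It follows from the vertex operator formula of [GN1], in which the derivative terms carry a factor that vanishes at $w=1$. See also [KTs, §4].

For (c) put $n=bd$. By continuity we may assume $q\neq1$. The shuffle formula of [N, §3] expresses $p_d^{(r)}\cdot1$ as a sum over standard tableaux $\mathsf T$ of terms
$$\frac{(1-z)^n}{1-z^d}\cdot\frac{c_{\mathsf T}}{\prod_{i<n}(1-q\chi_{i+1}/\chi_i)}\,P_{\mathrm{shape}(\mathsf T)}.$$
Here $\chi_i$ is the weight of the box labeled $i$. The factor $c_{\mathsf T}$ is a Laurent polynomial times a product of Pieri coefficients, so it is regular at $z=1$. A term survives at $z=1$ only if all $n-1$ denominators vanish. Each box then lies one column to the right of the previous one, so $\mathsf T$ is a row. At $z=1$ we have $P_{(n)}=p_n$. Its coefficient is $w^\gamma$ by (2.1), since only the term $e_1^d$ of $p_d$ can produce a single row. ∎

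## 3. Framed quiver representations

### 3.1. Cuspidal functions

Let $k=\mathbb F_q$. Let $V$ be an $n$-dimensional $k$-vector space graded by an abelian group with a chosen element $r$. We will use the groups $\frac1b\mathbb Z$ and $\mathbb R/\mathbb Z$, and the trivial group. Put
$$N_e(V)=\{(A,u): AV_t\subset V_{t+r+e}\text{ for all }t,\ u\in V_e\}.$$

The graded automorphisms of $V$ act on $N_0(V)$. Every stabilizer is an open subset of an affine space, so it is smooth and connected. By Lang's theorem, two pairs that are conjugate over $\overline k$ are conjugate over $k$. We call $(A,u)$ nilpotent if $A$ is nilpotent.

A **splitting** of $(A,u)\in N_0(V)$ is a decomposition $V=V'\oplus V''$ into graded $A$-stable subspaces with $u\in V'$ and $V''\ne0$. A pair with no splitting is **indecomposable**. An invariant real function $\psi$ on $N_0(V)$ is **cuspidal** if, for every pair and every splitting of it,
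$$\sum_{B\in\mathrm{Hom}_r(V'',V')}\psi(A+B,u)=0.\tag{3.1}$$
The subscript $r$ denotes maps of degree $r$.

Part (b) of the next lemma is known, see [BB].

**Lemma 3.1.** *(a) A nonzero cuspidal function is nonzero at some indecomposable pair.*

*(b) A nilpotent indecomposable pair is determined by a partition $\lambda\vdash n$. The degrees of its underlying space are $r$ times the contents of $\lambda$.*

*Proof.* (a) Choose $(A,u)$ in the support with orbit of maximal dimension, and suppose that it has a splitting. Rescaling $B$ degenerates $(A+B,u)$ to $(A,u)$. So each $(A+B,u)$ is either conjugate to $(A,u)$ or has a larger orbit. The sum (3.1) is then a positive multiple of $\psi(A,u)$, a contradiction.

(b) Decompose $V$ into graded Jordan chains. The vector $u$ has a nonzero component in each chain, and we may assume that this component is a basis vector of the chain. Suppose that the $i$-th chain has $\beta_i$ basis vectors before this one and $\alpha_i$ after it.

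If $\alpha_i\ge\alpha_j$ and $\beta_i\le\beta_j$ for some $i\neq j$, a homomorphism between the two chains carries one marked vector to the other. An automorphism then removes the $j$-th component of $u$, which is impossible. Hence, after reordering, both sequences are strictly decreasing. Let $\lambda$ have Frobenius coordinates $(\alpha\,|\,\beta)$. The chains are its diagonal hooks. ∎

For a graded flag $0=U_0\subset\dots\subset U_h=V$ and an index $0\le j\le h$, define subspaces of $N_0(V)$ by
$$L^-(U,j)=\{AU_i\subset U_{i-1},\ u\in U_j\},\qquad L(U,j)=\{AU_i\subset U_i,\ u\in U_j\}.$$
In the next lemma, averages are taken over graded automorphisms.

**Lemma 3.2.** *(a) Every invariant function supported on nilpotent pairs is a linear combination of averages of the functions $1_{L^-(U,j)}$.*

*(b) Let $L\subset N_0(V)$ be a subspace whose annihilator under the trace pairing consists of nilpotent pairs. Then the average of $1_L$ is a linear combination of averages of the functions $1_{L(U,j)}$.*

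*Proof.* Let $(A,u)$ be nilpotent, and let $W$ be the subspace obtained by applying the centralizer of $A$ to $u$. The subspaces $A^iW$ and $(A^i)^{-1}W$ form a graded flag $U$ with $W=U_j$ for some $j$. Let $\mathfrak p$ be its parabolic subalgebra in $\mathfrak{gl}(V)$, with nilradical $\mathfrak n$.

Achar and Henderson [AH, §3] prove that the parabolic orbit of $(A,u)$ is dense in $\mathfrak n\oplus W$. Since the stabilizer is smooth, the map
$$\mathfrak p\to\mathfrak n\oplus W,\qquad C\mapsto([C,A],Cu)$$
is surjective. Its degree zero part is then surjective as well, so the graded orbit of $(A,u)$ meets $L^-(U,j)$ in a dense subset. The average of $1_{L^-(U,j)}$ is therefore nonzero on this orbit, and otherwise is supported on smaller orbits. Part (a) follows by induction on the dimension of the orbit.

For (b), transposition identifies the dual of $N_0(V)$ with $N_0(V^*)$, where $(V^*)_t=(V_t)^*$. Apply (a) to the average of $1_{L^\perp}$ and take Fourier transforms. The annihilators of the spaces $L^-$ are the spaces $L(U,j)$. ∎

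### 3.2. A vanishing theorem

For an operator $A$ on an ungraded space $V$, let $\mathcal S(A)\in\Lambda_n$ be the generating function of $A$-stable flags. Thus $\langle\mathcal S(A),h_\mu\rangle$ counts stable flags with steps $\mu$. This number does not depend on the order of the steps, because the Hall algebra of $k[y]$ is commutative. Define
$$\Phi(A,u;X,Y)=\sum_{W}\mathcal S(A|_W)[X]\;\mathcal S(A|_{V/W})[Y],\qquad \phi_\mu(A,u)=\langle\Phi(A,u;X,-X),h_\mu\rangle,$$
where $W$ runs over $A$-stable subspaces containing $u$, and $-X$ is plethystic. These functions lie in the mirabolic Hall bimodule of [FGT].

Expand $h_\mu[X-Y]$ in the basis $h_\alpha[X]h_\beta[Y]$. This writes $\phi_\mu$ as a linear combination of indicator functions of subspaces
$$\{(A,u):AU_i\subset U_i,\ u\in U_j\},\quad\text{where either }U_j\ne V\text{ or the flag }U\text{ has steps }\mu.\tag{3.2}$$

**Lemma 3.3.** *The function $\phi_\mu$ is cuspidal for the trivial grading.*

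*Proof.* Take a splitting with $A=A'\oplus A''$, and fix stable flags in $V'$ and $V''$. Let $c$ be the codimension of the flag-preserving maps in $\mathrm{Hom}(V'',V')$. There are $q^c$ flags in $V$ that induce the given ones. Each is stable under a proportion $q^{-c}$ of the operators $A+B$. Hence the average of $\Phi(A+B,u;X,Y)$ over $B$ is
$$\Phi(A',u;X,Y)\;\mathcal S(A'')[X+Y].$$
This vanishes at $Y=-X$, because $V''\neq0$. ∎

Now let $r=a/b>0$, and grade $V$ by $\frac1b\mathbb Z$. Put $|V|=\sum_tt\dim V_t$ and
$$\mathrm{Res}\,\phi_\mu(\xi)=\sum_{\eta\in N_{>0}(V)}\phi_\mu(\xi+\eta),\qquad\xi\in N_0(V).$$

**Theorem 3.4.** *If $\mathrm{Res}\,\phi_\mu\ne0$, then $|V|\ge r\kappa(\mu)$.*

*Proof.* *Step 1: the degrees are bounded below.* Suppose that some degree is less than $-nr$. Then there is $\tau\le0$ such that no degree lies in $[\tau-r,\tau)$ and $V''=V_{<\tau}\ne0$. Put $V'=V_{\ge\tau}$. Every pair in $N_{\ge0}$ preserves $V'$ and has its vector in $V'$. Also $\mathrm{Hom}(V'',V')\subset N_{>0}$. So $\mathrm{Res}\,\phi_\mu=0$ by Lemma 3.3.

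We may therefore assume that $|V|$ is minimal among all gradings for which $\psi=\mathrm{Res}\,\phi_\mu$ is nonzero.

*Step 2: $\psi$ is cuspidal.* Given a splitting of $\xi\in N_0$, lower the degrees on $V''$ by $1/b$. Then $\xi\in N_0^{\rm new}$, and comparing blocks gives
$$N^{\rm new}_{>0}\subset N_{>0}+\mathrm{Hom}_r(V'',V')\subset N^{\rm new}_{\ge0}.\tag{3.3}$$
The sum (3.1) is thus a sum of values of $\mathrm{Res}^{\rm new}\phi_\mu$. These vanish by minimality.

*Step 3: finding a flag.* Writing $\zeta_0$ for the degree zero part of $\zeta$, we have
$$0<\sum_{\xi\in N_0}\psi(\xi)^2=\sum_{\zeta\in N_{\ge0}}\psi(\zeta_0)\,\phi_\mu(\zeta).$$
Expand $\phi_\mu$ as in (3.2). Any flag $U$ is carried to its associated graded flag by an element of $1+\mathrm{End}_{>0}(V)$, and such an element does not change $\zeta_0$. Hence the term of $(U,j)$ is a multiple of the sum of $\psi$ over $L(\mathrm{gr}\,U,j)$. If $U_j\ne V$, this sum is zero by Step 2. So there is a graded flag with steps $\mu$ such that $\psi$ has nonzero sum over the pairs whose operator preserves it.

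*Step 4: reading off a tableau.* Refine this flag to a complete graded flag $U_\bullet$, taking higher degrees first within each step. Since $A$ raises degrees, the set of operators preserving the flag is unchanged.

Define $\psi_i$ on $N_0(V/U_i)$ by summing $\psi$ over all pairs that preserve $U_1,\dots,U_i$ and induce the given pair on the quotient. By Step 3, $\psi_i\ne0$. It is also cuspidal. Indeed, if $V'$ is the preimage of the first summand of a splitting, the sum (3.1) for $\psi_i$ breaks into sums (3.1) for $\psi$ along $\mathrm{Hom}_r(V/V',V')$.

By Lemma 3.1, the degrees of $V/U_i$ are $r$ times the contents of a partition $\lambda^{(i)}$. As $i$ decreases from $n$ to $0$, these partitions grow one box at a time. Within a step of the original flag, the boxes are added in weakly increasing order of content, so they form a horizontal strip. Thus $\lambda=\lambda^{(0)}$ carries a semistandard tableau whose weight is a rearrangement of $\mu$. It follows that $\lambda\ge\mu$, and $|V|=r\kappa(\lambda)\ge r\kappa(\mu)$. ∎

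## 4. Counting lattices

### 4.1. Norms and orbital integrals

Let $\mathcal O=k[[x]]$, $F=k((x))$ and $\mathbf N=\mathrm{End}(F^n)\oplus F^n$. The **slope** of $(A,u)\in\mathbf N$ is the least valuation of an eigenvalue of $A$. For a lattice $M$, let $[M]$ be its relative length over $\mathcal O^n$, so that $[x^{-1}\mathcal O^n]=n$.

A **norm** is a function of the form $\nu(\sum c_ie_i)=\min_i(\mathrm{val}\,c_i+t_i)$, for a basis $e_i$ of $F^n$ and real numbers $t_i$. We call such a basis adapted. Any two norms have a common adapted basis. We put
$$M_\nu=\{\nu\ge0\},\qquad |\nu|=\sum t_i+\Big[\bigoplus\mathcal Oe_i\Big].$$
The **type** of $\nu$ is the multiset of the $t_i$ in $\mathbb R/\mathbb Z$. It determines $\nu$ up to $GL_n(F)$. The associated graded space $\mathrm{gr}\,\nu$ is $n$-dimensional and graded by $\mathbb R/\mathbb Z$. Set
$$\mathbf N_{\nu,r}=\{(A,u):\nu(Av)\ge\nu(v)+r\text{ for all }v\neq0,\ \nu(u)\ge0\},$$
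and define $\mathbf N^+_{\nu,r}$ by strict inequalities. Then $\mathbf N_{\nu,r}/\mathbf N^+_{\nu,r}=N_0(\mathrm{gr}\,\nu)$.

A test function is a locally constant function on $\mathbf N$ with compact support. A compactly supported signed measure $\sigma$ is **admissible** if, for each test function $\phi$, there is $c$ such that $\sigma(h\phi)=0$ for all $h\in GL_n(F)$ with $h\mathcal O^n\not\supset x^c\mathcal O^n$. For such $\sigma$, the following are Laurent series in $z$:
$$O_\sigma(\phi)=\int_{GL_n(F)}z^{[h\mathcal O^n]}\sigma(h\phi)\,dh,\qquad \mathcal Z^r_\sigma(\mathbf t)=\sum_{\nu\text{ of type }\mathbf t}z^{[M_\nu]}\sigma(\mathbf N_{\nu,r}),$$
$$Z_\sigma=\sum_Mz^{[M]}\int_{\mathrm{End}(M)\oplus M}\mathcal S(A|_{M/xM})\,d\sigma .$$

If $\nu$ has type $\mathbf t$, then $\mathcal Z^r_\sigma(\mathbf t)$ and $O_\sigma(1_{\mathbf N_{\nu,r}})$ differ by a monomial factor independent of $\sigma$. The coefficient of $m_\mu$ in $Z_\sigma$ is $\mathcal Z^0_\sigma(\mathbf t)$, for any $\mathbf t$ with multiplicities $\mu$.

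### 4.2. Changing the slope

**Proposition 4.1.** *For each $r\ge0$ there is a linear map $\Theta_r$ such that*
$$Z_\sigma=\Theta_r(\mathcal Z^r_\sigma)$$
*for every admissible $\sigma$ supported on pairs of slope at least $r$. The map $\Theta_r$ involves finitely many types and has Laurent polynomial coefficients.*

*Proof.* Let $\mathcal F_s$ be the span of the functions $1_{\mathbf N_{\nu,s}}$. Let $\mathcal K$ be spanned by the test functions that vanish on all pairs of slope at least $r$, together with the differences $h\phi-\phi$ for $\det h\in\mathcal O^\times$. Each $O_\sigma$ kills $\mathcal K$. So it suffices to prove that $\mathcal F_0\subset\mathcal F_r+\mathcal K$.

We begin with an observation. Let $U$ be a graded flag in $\mathrm{gr}\,\nu$, and fix an index $j$. Choose an adapted basis compatible with $U$. Define $\nu_\epsilon$ by adding $(j-i)\epsilon$ to the value of $\nu$ on the basis vectors in $U_i\setminus U_{i-1}$. For all small $\epsilon>0$, the preimages in $\mathbf N_{\nu,s}$ of $L^-(U,j)$ and $L(U,j)$ are, respectively,
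$$\mathbf N_{\nu_\epsilon,s+\epsilon}\qquad\text{and}\qquad\mathbf N_{\nu_\epsilon,s}.\tag{4.1}$$

Fix $\phi\in\mathcal F_0$, and let $s$ be the supremum of the $s'\in[0,r]$ with $\phi\in\mathcal F_{s'}+\mathcal K$.

*The supremum is attained.* We may assume $s>0$. Up to conjugation, it is enough to consider norms adapted to the standard basis with $t_i\in[0,1]$. For $s'\in[0,r]$ these give finitely many lattices $\mathbf N_{\nu,s'}$. So if $s'<s$ is close enough to $s$, each lattice $\mathbf L$ occurring at $s'$ equals $\mathbf N_{\nu_i,s_i}$ along a sequence $(\nu_i,s_i)\to(\nu,s)$ with $s_i<s$. Then
$$\mathbf N^+_{\nu,s}\subset\mathbf L\subset\mathbf N_{\nu,s}.$$

Fix $i$ and give the basis vectors the weights $\nu_i-\nu$. The image $L\subset N_0(\mathrm{gr}\,\nu)$ of $\mathbf L$ contains every operator that does not lower these weights. The operators in its annihilator therefore raise the weights strictly, and are nilpotent. By Lemma 3.2(b) and (4.1), $1_{\mathbf L}\in\mathcal F_s+\mathcal K$. Here we use that graded automorphisms lift to the compact stabilizer of $\nu$. Hence $\phi\in\mathcal F_s+\mathcal K$.

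*The supremum equals $r$.* Suppose that $s<r$. A pair in $\mathbf N_{\nu,s}$ of slope at least $r$ has nilpotent image in $N_0(\mathrm{gr}\,\nu)$. Modulo $\mathcal K$, we may thus restrict $1_{\mathbf N_{\nu,s}}$ to the preimage of the nilpotent pairs. By Lemma 3.2(a) and (4.1), the result lies in $\mathcal F_{s+\epsilon}+\mathcal K$ for all small $\epsilon>0$. Only finitely many norms are involved in $\phi$, so this contradicts the choice of $s$. ∎

### 4.3. Cuspidal measures

Fix $r=a/b>0$, and let $\nu$ be a norm with values in $\frac1b\mathbb Z$. Take a cuspidal function $\psi$ on $N_0(\mathrm{gr}\,\nu)$, pull it back to $\mathbf N_{\nu,r}$, and multiply it by Haar measure. We call the result a **cuspidal measure at $\nu$**, and denote it again by $\psi$. It is **nilpotent** if the function is supported on nilpotent pairs. In that case the measure is supported on slopes greater than $r$.

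**Lemma 4.2.** *A cuspidal measure $\psi$ at $\nu$ is admissible. If $\phi$ is pulled back from $\mathbf N_{\nu',r}/\mathbf N^+_{\nu',r}$, then $\psi(\phi)=0$ unless $\nu'\ge\nu$.*

*Proof.* Divide a basis adapted to $\nu$ into two parts, spanning $V'$ and $V''\ne0$. By (3.1), a test function $\phi$ satisfies $\psi(\phi)=0$ whenever both of the following hold:

1. On the support of $\phi$, the components in $\mathrm{Hom}(V',V'')\oplus V''$ lie in $\mathbf N^+_{\nu,r}$.
2. The function $\phi$ is invariant under translation by $\mathrm{Hom}(V'',V')\cap\mathbf N_{\nu,r}$.

For the second assertion, choose a basis adapted to both norms, and let $V''$ be spanned by the $e_i$ with $\nu'(e_i)<\nu(e_i)$. Both conditions then hold.

For admissibility, write $h\mathcal O^n=\bigoplus x^{c_i}\mathcal Oe_i$ in a basis adapted to $\nu$, with $\nu(e_i)\in[0,1)$. If some $c_i$ is very large, the set $\{0,c_1,\dots,c_n\}$ has a large gap above $0$. Let $V''$ be spanned by the basis vectors above the gap. Both conditions hold for $h\phi$ once the gap exceeds a constant depending only on $\phi$ and $r$. ∎

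**Proposition 4.3.** *If $\psi$ is a cuspidal measure at $\nu$, then $z^{-|\nu|}\overline Z_\psi$ is balanced.*

*Proof.* A flag in $M/xM$ is a periodic chain of lattices. If its marked member is $M'/xM$, we may base the chain at $M'$ instead of $M$. This gives
$$\sum_Mz^{[M]}\int_{\mathrm{End}(M)\oplus M}\Phi(A,u;X,Y)\,d\psi=Z_\psi[X+zY],$$
where $\Phi$ is evaluated on $M/xM$. Only finitely many chains contribute in each degree. Setting $Y=-X$, we obtain
$$\langle\overline Z_\psi,h_\mu\rangle=\sum_Mz^{[M]}\int_{\mathrm{End}(M)\oplus M}\phi_\mu\,d\psi.\tag{4.2}$$

A basis of $M$ adapted to $\nu$ grades $V=M/xM$ by $\frac1b\mathbb Z$, with $|V|=|\nu|-[M]$. Suppose that a coset of $\mathbf N^+_{\nu,r}$ in $\mathbf N_{\nu,r}$ meets $\mathrm{End}(M)\oplus M$. The intersection then maps onto a coset of $N_{>0}(V)$ in $N_{\ge0}(V)$, with fibers of equal volume. So the integral in (4.2) is a combination of values of $\mathrm{Res}\,\phi_\mu$. By Theorem 3.4, it vanishes unless
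$$[M]\le|\nu|-r\kappa(\mu).$$
Thus $\overline Z_\psi$ is a Laurent polynomial, and it satisfies the first bound of Lemma 2.2 with $s=|\nu|$.

For the second bound, let $\widehat\psi$ be the Fourier transform of $\psi$ in the vector variable. We use an additive character of the constant term of the pairing, and we transpose $A$. Then $\widehat\psi$ is pulled back from $\mathbf N_{\nu^*,r}/\mathbf N^+_{\nu^*,r}$, where $\nu^*$ is the dual norm and $|\nu^*|=-|\nu|$.

The annihilator of $M$ is $M^\perp=xM^*$, and $z^{[M]}\mathrm{vol}(M)=w^{[M^\perp]+n}$. Applying the Plancherel formula to each chain of lattices gives
$$Z_\psi(z)=\mathrm{const}\cdot w^nZ_{\widehat\psi}(w),$$
again with finitely many contributing chains in each degree. The derivation of the upper bound above used cuspidality only for this finiteness, so it applies to $\widehat\psi$. It gives
$$\deg_w\langle Z_\psi[X(1-w)],h_\mu\rangle\le n-|\nu|-r\kappa(\mu).$$
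Lemma 2.2 finishes the proof. ∎

Choose one norm of each type with values in $\frac1b\mathbb Z$, and a basis of the nilpotent cuspidal measures at each of them. Call the resulting measures $\psi_1,\dots,\psi_p$. By Lemma 3.1, $p$ is at most the number of partitions of $n$.

**Proposition 4.4.** *If $\sigma$ is admissible and supported on slopes greater than $r$, then $\mathcal Z^r_\sigma$ is an $\mathbb R((z^{1/b}))$-linear combination of the $\mathcal Z^r_{\psi_i}$.*

*Proof.* For $\nu$ with values in $\frac1b\mathbb Z$ and $\xi\in N_0(\mathrm{gr}\,\nu)$, put
$$D_\sigma(\nu,\xi)=z^{|\nu|}O_\sigma\big(1_{\xi+\mathbf N^+_{\nu,r}}\big).$$
This depends only on the conjugacy class of $(\nu,\xi)$, and there are finitely many classes. It vanishes unless $\xi$ is nilpotent. These series determine $\mathcal Z_\sigma^r$ linearly. Indeed, for any norm $\nu'$ and for $\nu=\lfloor b\nu'\rfloor/b$, we have $\mathbf N^+_{\nu,r}\subset\mathbf N_{\nu',r}\subset\mathbf N_{\nu,r}$.

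Let $D$ be a nonzero linear combination of such functions $D_\sigma$. Given a splitting of $\xi$, lift it to $F^n$, and lower $\nu$ by $1/b$ on $V''$ to get a norm $\nu^-$. As in (3.3), the sum $\sum_BD(\nu,\xi+B)$ equals $z^{|\nu|-|\nu^-|}$ times a sum of values of $D(\nu^-,\cdot)$. The exponent is positive. Hence the coefficient of the lowest power of $z$ occurring anywhere in $D$ is a family of cuspidal functions supported on nilpotent pairs.

Now let $\psi$ be a nilpotent cuspidal measure at $\nu$. If $\nu'\ge\nu$ and $\nu'\neq\nu$, then $|\nu'|>|\nu|$. By Lemma 4.2, the lowest coefficient of $D_\psi$ is therefore a positive multiple of $\psi$ at $\nu$, and zero at the other types. So we can cancel the lowest term of $D$ by subtracting multiples of the $D_{\psi_i}$. Repeating this step gives a $z$-adically convergent expansion. ∎

## 5. Singular curves

In Sections 5.1 and 5.2 we work over $k=\mathbb F_q$, whose characteristic is assumed large compared with $n$. We define $Z_f$ by counting points.

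Let $\xi_f=(y,1)\in\mathbf N$, written in the basis $1,y,\dots,y^{n-1}$ of $E=F[y]/(f)$. The point mass at $\xi_f$ is admissible, because $1$ is a cyclic vector. The ring $R$ satisfies $\mathrm{Hom}_{\mathcal O}(R,\mathcal O)\cong R$. Duality therefore matches ideals of colength $j$ with $y$-stable lattices $M\ni1$ such that $[M]=j$, and it matches the flags as well. So $Z_f$ is the series attached in Section 4.1 to this point mass. We write $\mathcal Z^r_f$ for the corresponding function of types.

### 5.1. Factorization

For functions of types, put $(\mathcal Z*\mathcal Z')(\mathbf t)=\sum_{\mathbf t=\mathbf t'\sqcup\mathbf t''}\mathcal Z(\mathbf t')\mathcal Z'(\mathbf t'')$. We keep the notation of Section 1.2, and we assume that an element $y'$ as in (1.2) exists over $k$. Let $\nu_1$ be the norm on $E_1$ with adapted basis $y^j$ and values $\nu_1(y^j)=jr$, for $0\le j<bd$. Then $|\nu_1|=r\binom{bd}2$.

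**Lemma 5.1.** *(a) Let $A=A_0\oplus A_1$, where $A_0$ has slope greater than $r$ and all eigenvalues of $A_1$ have valuation $r$. Every norm that $A$ raises by at least $r$ is a direct sum of norms on the two summands. In particular,*
$$\mathcal Z^r_{f_0f_1}=z^{rlbd}\,\mathcal Z^r_{f_0}*\mathcal Z^r_{f_1}.$$

*(b) The function $\mathcal Z^r_{f_1}$ is obtained from $Z_g$ by a linear map that depends only on $r$ and $d$.*

*Proof.* (a) The operator $T=x^{-a}A^b$ does not decrease such a norm. The two projectors lie in $\mathcal O[T]$, so they do not decrease it either. The exponent $rlbd$ is the colength of $R$ in $R_{f_0}\times R_{f_1}$, which is the valuation of the resultant.

(b) Suppose that $y$ raises $\nu$ by at least $r$. Both $T$ and $y'$ are units of $\mathcal O[T]$, so they preserve $\nu$. Hence $y$ and $\varpi^a$ shift $\nu$ by exactly $r$, and $\varpi$ shifts it by exactly $1/b$. Thus $b\nu$ is a norm over $k((\varpi))$ that $y'$ does not decrease. The converse is clear.

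So $\mathcal Z^r_{f_1}$ and $\mathcal Z^0_g$ count the same norms, with a fixed relabeling of types. Their powers of $z$ differ by the colength of $R_{f_1}$ in $R_g$. Both $R_g$ and $M_{\nu_1}$ are the smallest lattice $M_\nu$ that occurs. The colength is therefore $\sum_{j<bd}\lfloor jr\rfloor$. ∎

Call $f_1$ **generic of type $\rho\vdash d$** if $g$ modulo $\varpi$ is squarefree, with irreducible factors of degrees $\rho_i$. Then $R_g=\prod_i\mathbb F_{q^{\rho_i}}[[\varpi]]$, so
$$Z_g=\prod_i\frac{p_{\rho_i}}{1-z^{\rho_i}},\qquad\overline Z_g=p_\rho.$$
Every type occurs. Indeed, since $q$ is large, the algebra $\prod_i\mathbb F_{q^{\rho_i}}$ has an element $y'$ whose $b$-th power is an invertible generator, and we can take $y=\varpi^ay'$.

**Lemma 5.2.** *Let $f_1$ be generic, and let $\psi$ be a nilpotent cuspidal measure at a norm $\nu$ on $F^l$, where $l=0$ is allowed. There is a cuspidal measure $\psi'$ at $\nu\oplus\nu_1$ such that $\mathcal Z^r_{\psi'}=\mathcal Z^r_\psi*\mathcal Z^r_{f_1}$.*

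*Proof.* Let $\xi_1$ be the image of $\xi_{f_1}$ in $N_0(\mathrm{gr}\,\nu_1)$. Its operator is invertible and its vector is cyclic. Every graded pair decomposes into a nilpotent part and an invertible part. Set $\psi'(\xi)=\psi(\xi_{\rm nil})$ if $\xi_{\rm inv}\cong\xi_1$, and $\psi'(\xi)=0$ otherwise.

We check (3.1). If $A$ is not nilpotent on $V''$, then $u$ does not generate the invertible part, so every term vanishes. If $A$ is nilpotent on $V''$, the component of $B$ mapping to $V'_{\rm inv}$ can be removed by a conjugation that fixes $u$. The sum then reduces to (3.1) for $\psi$. So $\psi'$ is cuspidal.

Up to a constant, $\psi'$ is the average of $\sum_{\xi_0}\psi(\xi_0)1_{\xi_0\oplus\xi_1}$. Let $\Omega_0$, $\Omega_1$ and $\Omega$ be the cosets lying over $\xi_0$, $\xi_1$ and $\xi_0\oplus\xi_1$. Consider the map
$$(C,\eta_0,\eta_1)\mapsto(1+C)\cdot(\eta_0\oplus\eta_1)\in\Omega,$$
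where $\eta_i\in\Omega_i$ and $C$ is block off-diagonal and strictly increases $\nu\oplus\nu_1$. The commutator with the operator of $\xi_0\oplus\xi_1$ is invertible on off-diagonal blocks. Hence the map is bijective on each graded piece, so it is a measure-preserving bijection. Grouping norms into orbits of the stabilizer of $\nu\oplus\nu_1$, we may therefore replace $\Omega$ by $\Omega_0\times\Omega_1$ when computing $\mathcal Z^r$.

Each point of $\Omega_1$ is conjugate, under the stabilizer of $\nu_1$, to the pair of a polynomial with the same leading form as $f_1$. By Hensel's lemma this polynomial is generic of the same type. So it has the same $\mathcal Z^r$, by Lemma 5.1(b). After rescaling $\psi'$, Lemma 5.1(a) gives the claim. ∎

The next lemma is the usual relation between zeta functions of orders and orbital integrals, compare [Y].

**Lemma 5.3.** *Let $f$ be separable. Then $Z_f$ is rational and is regular at $z=1/q$. If $f$ is irreducible, its pole at $z=1$ is at most simple. For any factorization $f=f'f''$ into monic polynomials, $Z_f=Z_{f'}Z_{f''}$ at $z=1/q$.*

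*Proof.* Normalize Haar measure on $E$ by $\mathrm{vol}(R)=1$. Write $\mathrm{ord}$ for the valuation of the norm map to $F$, and $\mathcal S(M)$ for $\mathcal S(y|_{M/xM})$. The group $E^\times$ has finitely many orbits on $R$-lattices. The lattices in the orbit of $M$ that contain $1$ are the $v^{-1}M$ with $v\in M\cap E^\times$. Hence
$$Z_f=\sum_{M\bmod E^\times}\frac{\mathcal S(M)\,z^{[M]}}{\mathrm{vol}(\mathrm{Aut}\,M)}\int_M(qz)^{\mathrm{ord}\,v}\,dv.$$
Each integral is rational. Its denominator has one factor $1-z^e$ for each field factor of $E$, where $e$ is the residue degree. This proves the first two assertions.

Let $\widetilde R$ be the normalization of $R$, and let $\Pi\subset E^\times$ be generated by uniformizers of the field factors. At $z=1/q$ the formula becomes
$$Z_f(1/q)=\mathrm{vol}(\widetilde R^\times)^{-1}\sum_{M\bmod\Pi}\mathcal S(M).$$

Let $c$ be the valuation of the resultant of $f'$ and $f''$. Fix stable periodic chains of lattices in $E'$ and $E''$, and let $\mathfrak h\subset\mathrm{Hom}(E'',E')$ be the lattice of maps that respect them. The stable chains in $E$ that induce the given ones on the subspace $E'$ and the quotient $E''$ correspond to classes $B\bmod\mathfrak h$ with $yB-By\in\mathfrak h$. There are $q^c$ such classes. So the sum over $M$ is $q^c$ times the product of the sums for $f'$ and $f''$. The volume acquires the same factor, since $R$ has colength $c$ in $R'\times R''$. ∎

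### 5.2. The cabling formula over a finite field

**Theorem 5.4.** *Formula (1.3) holds over $k$, and $\overline Z_{y^n}=P_{(n)}$.*

*Proof.* *Step 1: $f_0=1$ and $f_1$ is generic of type $\rho$.* We must show that $\overline Z_{f_1}=w^{-\gamma}p_\rho^{(r)}\cdot1$. After multiplication by $z^{-r\binom n2}$, both sides are balanced. For the left side this follows from Lemma 5.2 and Propositions 4.1 and 4.3. For the right side it is Proposition 2.3(a). By Lemma 2.1, it suffices to compare the two sides at one value of $z$.

Suppose first that $\rho=(d)$, so that $f_1$ is irreducible. The pole of $Z_{f_1}$ at $z=1$ is at most simple, so $\overline Z_{f_1}|_{z=1}$ is a multiple of $p_n$. By Lemma 2.1, the coefficient of $m_{(n)}$ in $\overline Z_{f_1}$ is constant. Setting $z=0$ shows that it equals $1$. Thus $\overline Z_{f_1}|_{z=1}=p_n$, in agreement with Proposition 2.3(c).

For general $\rho$, we compare at $z=1/q$, where $w=1$. Both sides factor over the parts of $\rho$, by Lemma 5.3 and Proposition 2.3(b). The factors agree by the case just treated.

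*Step 2: $f_0$ is arbitrary and $f_1$ is generic of type $\rho$.* For an admissible measure $\sigma$ in rank $l$ supported on slopes greater than $r$, define
$$\Delta(\sigma)=z^{rlbd}\,\overline{\Theta_r(\mathcal Z^r_\sigma*\mathcal Z^r_{f_1})}-w^{-\gamma}\,p_\rho^{(r)}\cdot\overline{\Theta_r(\mathcal Z^r_\sigma)}.$$
This is linear in $\mathcal Z^r_\sigma$. By Lemma 5.1(a), $\Delta(f_0)$ is the difference between the two sides of (1.3). By Proposition 4.4, it suffices to prove that $\Delta(\psi_i)=0$ for each $i$.

Let $s_i=|\nu|$, where $\nu$ is the norm of $\psi_i$. Put
$$Y_i=z^{-s_i}\overline Z_{\psi_i},\qquad\Delta_i=z^{-s_i}\Delta(\psi_i).$$
The $Y_i$ are balanced by Proposition 4.3. The functions $z^{-r\binom n2+r\binom l2}\Delta_i$ are also balanced, by Lemma 5.2 and Propositions 4.3 and 2.3(a). So it is enough to show that each $\Delta_i$ vanishes at $z=1/q$.

Choose an integer $c>r$. For each $\tau\vdash l$, let $f_\tau$ be generic of slope $c$ and type $\tau$. By Step 1,
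$$\overline Z_{f_\tau}=w^{-c\binom l2}\nabla^cp_\tau.\tag{5.1}$$
These functions are linearly independent. By Lemma 2.1 for the slope $c$, they remain independent at $z=1/q$. Proposition 4.4 provides a matrix $(c_{\tau i})$ with
$$\overline Z_{f_\tau}=\sum_ic_{\tau i}Y_i,\qquad\Delta(f_\tau)=\sum_ic_{\tau i}\Delta_i.$$

There are at most as many indices $i$ as partitions $\tau$. So the matrix is square, and the $Y_i$ are linearly independent. By Lemma 2.1, they too remain independent at $z=1/q$. The first equation now shows that the matrix is rational in $z^{1/b}$, and that it is regular and invertible at $z=1/q$.

Each $\Delta(f_\tau)$ vanishes at $z=1/q$, by Lemma 5.3, Proposition 2.3(b) and Step 1. The second equation then shows that each $\Delta_i$ vanishes there, as required.

*Step 3: the general case.* By Proposition 4.1 and Lemma 5.1, the left side of (1.3) depends linearly on $\overline Z_g$. So does the right side. By Step 2 they agree on the basis $p_\rho$.

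*Step 4: the curve $y^n=0$.* Take $l=n$ in (5.1) and let $c\to\infty$. Then $f_\tau\to y^n$, and the left side converges $z$-adically to $\overline Z_{y^n}$. The eigenvalue of $w^{-\binom n2}\nabla$ on $P_\lambda$ is $1$ for $\lambda=(n)$, and is divisible by $z$ otherwise. The coefficient of $P_{(n)}$ in $p_\tau$ is $1$. So the right side converges to $P_{(n)}$. ∎

### 5.3. Complex curves

*Proof of Theorem 1.4.* Each $\mathrm{PHilb}^\mu_j(f)$ depends only on a finite jet of $f$. Truncating the Puiseux series of the roots at a high order changes neither this jet nor the steps of the recursion in Section 1.2. We may thus assume that all coefficients involved lie in a finitely generated subring $S\subset\mathbb C$. In $S$, invert the small primes and the finitely many nonzero coefficients and differences that the recursion uses.

After any specialization $S\to\mathbb F_q$, the recursion takes the same steps. By Theorem 5.4 and Proposition 2.3, the number of $\mathbb F_q$-points of $\mathrm{PHilb}^\mu_j(f)$ is a fixed Laurent polynomial in $q$. It takes integer values at infinitely many $q$, so it is a polynomial. Katz's theorem [K] states that in this situation the counting polynomial is the Hodge–Deligne polynomial. The formulas of Theorem 5.4 therefore hold over $\mathbb C$. ∎

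*Proof of Theorem 1.2.* For $f=y^n-x^m$ we have $f_0=1$ and $\overline Z_g=p_1^d$. Hence
$$\overline Z_f=w^{-\gamma}\big(p_1^{(r)}\big)^d\cdot1.\tag{5.2}$$
The map $Y\mapsto\overline{\omega Y}$ sends the modified Macdonald polynomial $\widetilde H_\lambda(X;w,z)$ to a multiple of $P_\lambda$. It converts the conventions of [KO] to those of [N], and turns $e_1[-MX^{a,b}]$ into $(1-z)w^{1-b}p_1^{(r)}$. Since $\gamma-d(b-1)=\delta$, we obtain
$$Z_f=w^{-\delta}(1-z)^{-d}\,\omega\mathsf F_{m,n}.$$

It remains to pass to Betti numbers. In [GSV, §7.4], the scheme $\bigsqcup_j\mathrm{PHilb}_j(f)$ is identified with the generalized affine Springer fiber of a vector that is good in the sense of [GKM]. That argument does not use coprimality. It only needs the matrix of $y$ at $x=1$ to be regular semisimple with a cyclic vector.

By [GKM], such a fiber is paved by iterated affine bundles over smooth projective varieties, so its homology is pure. As the Hodge–Deligne polynomial of $\mathrm{PHilb}_j(f)$ is a polynomial in $q$, its odd homology vanishes. Finally, Springer theory gives $H_*(\mathrm{PHilb}^\mu_j)\cong H_*(\mathrm{PHilb}_j)^{S_\mu}$. So $Z_f$ is the graded Frobenius character. ∎

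*Proof of Corollary 1.3.* For nilpotent $A$, the number $\langle\mathcal S(A),e_ih_{n-i}\rangle$ is $q^{\binom i2}$ times the number of subspaces of codimension $i$ that contain the image of $A$ [Mac, III.3]. Apply this to $y$ acting on $I/xI$, and use Katz's theorem as above. The series (1.1) then equals
$$\sum_i\mathsf a^i\langle Z_f,e_ih_{n-i}\rangle=\frac{w^{-\delta}}{(1-z)^d}\sum_i\mathsf a^i\langle\mathsf F_{m,n},h_ie_{n-i}\rangle.$$
By [KO, Corollary 1.3], which builds on [HM], the right side is the Poincaré series of the Khovanov–Rozansky homology of the torus link $T(m,n)$, up to the standard normalization. ∎

### 5.4. The Cherednik module

*Proof of Theorem 1.1.* We use the action of [GK], normalized as in [GSV, §7.5]. The generators $x_i$ raise $j$ by one, the generators $y_i$ lower it by one, and $S_n$ acts by the Springer action. The homology is even, hence equivariantly formal. So the graded Frobenius character of $U$ is $Z_f|_{q=1}$.

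At $q=1$ we have $P_\lambda=s_\lambda$. Every Schur coefficient of a balanced function is then a single monomial in $z$. By Proposition 2.3(b) and (c), the value of (5.2) at $z=w=1$ is $p_b^d$. Therefore
$$\mathrm{ch}\,U=z^{r\binom n2}\sum_{\pi\vdash n}\langle p_b^d,s_\pi\rangle\,z^{-r\kappa(\pi)}s_\pi\!\left[\tfrac X{1-z}\right].\tag{5.3}$$

We need two facts about the category $\mathcal O_{m/n}$.

- By Wilcox [W], the smallest support of a nonzero module has dimension $d$ in $\mathbb C^n$. The modules with this support form a semisimple category, whose simple objects are the $L_{m/n}(b\lambda)$ with $\lambda\vdash d$.
- By Etingof, Gorsky and Losev [EGL], up to a power of $z$,
$$\mathrm{ch}\,L_{m/n}(b\lambda)=\sum_{\pi\vdash n}\langle s_\lambda[p_b],s_\pi\rangle\,z^{-r\kappa(\pi)}s_\pi\!\left[\tfrac X{1-z}\right].\tag{5.4}$$

Since $\mathsf F_{m,n}$ is a polynomial in $z$ and $w$, Theorem 1.2 gives $\dim U_j=O(j^{d-1})$. Every finitely generated graded submodule of $U$ lies in $\mathcal O_{m/n}$. By the growth estimate it has minimal support, so it is a direct sum of modules $L_{m/n}(b\lambda)$. Each of these has Gelfand–Kirillov dimension exactly $d$, so the same estimate bounds the number of summands. Hence $U$ is itself a finite direct sum of these modules, with shifted gradings.

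The functions $s_\lambda[p_b]$ are linearly independent, and
$$p_b^d=\sum_{\lambda\vdash d}\dim V_\lambda\cdot s_\lambda[p_b].$$
Comparing (5.3) with (5.4) shows that $L_{m/n}(b\lambda)$ occurs exactly $\dim V_\lambda$ times. ∎

## References

- [AH] P. Achar, A. Henderson, *Orbit closures in the enhanced nilpotent cone*, Adv. Math. 219 (2008).
- [BB] G. Bellamy, M. Boos, *The (cyclic) enhanced nilpotent cone via quiver representations*, Manuscripta Math. 161 (2020).
- [BHM] P. Boixeda Alvarez, T. Hameister, X. Ma, *Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case*, arXiv:2611.14190.
- [C] I. Cherednik, *Riemann hypothesis for DAHA superpolynomials and plane curve singularities*, Commun. Number Theory Phys. 12 (2018).
- [CD] I. Cherednik, I. Danilenko, *DAHA approach to iterated torus links*, arXiv:1509.08351.
- [D] S. DeBacker, *Homogeneity results for invariant distributions of a reductive p-adic group*, Ann. Sci. École Norm. Sup. 35 (2002).
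- [EGL] P. Etingof, E. Gorsky, I. Losev, *Representations of rational Cherednik algebras with minimal support and torus knots*, Adv. Math. 277 (2015).
- [FGT] M. Finkelberg, V. Ginzburg, R. Travkin, *Mirabolic affine Grassmannian and character sheaves*, Selecta Math. 14 (2009).
- [GK] N. Garner, O. Kivinen, *Generalized affine Springer theory and Hilbert schemes on planar curves*, arXiv:2004.15024.
- [GKM] M. Goresky, R. Kottwitz, R. MacPherson, *Purity of equivalued affine Springer fibers*, Represent. Theory 10 (2006).
- [GN1] E. Gorsky, A. Neguț, *Refined knot invariants and Hilbert schemes*, J. Math. Pures Appl. 104 (2015).
- [GN2] E. Gorsky, A. Neguț, *Infinitesimal change of stable basis*, Selecta Math. 23 (2017).
- [GSV] E. Gorsky, J. Simental, M. Vazirani, *From representations of the rational Cherednik algebra to parabolic Hilbert schemes via the Dunkl–Opdam subalgebra*, arXiv preprint (2020).
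- [HM] M. Hogancamp, A. Mellit, *Torus link homology*, arXiv:1909.00418.
- [K] N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, *Mixed Hodge polynomials of character varieties*, Invent. Math. 174 (2008).
- [KO] D. Kim, J. Oh, *Shuffle theorem for torus link homology*, arXiv:2602.06338.
- [KTr] O. Kivinen, M.-T. Trinh, *The Hilb-vs-Quot conjecture*, arXiv:2310.19633.
- [KTs] O. Kivinen, C.-C. Tsai, *Shalika germs for tamely ramified elements in $GL_n$*, arXiv:2209.02509.
- [L] Y. Luan, *Hilbert scheme of points on non-reduced nodal curves*, arXiv:2604.03111.
- [Ma] X. Ma, *From Cherednik algebras to knot homology via cuspidal D-modules*, arXiv:2407.00971.
- [Mac] I. G. Macdonald, *Symmetric functions and Hall polynomials*, 2nd ed., Oxford, 1995.
- [Mau] D. Maulik, *Stable pairs and the HOMFLY polynomial*, Invent. Math. 204 (2016).
- [N] A. Neguț, *The m/n Pieri rule*, Int. Math. Res. Not. (2016), arXiv:1407.5303.
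- [O] A. Oblomkov, *Cabling and equisingularity for lattice counts on plane curve singularities*, arXiv:2611.39280.
- [ORS] A. Oblomkov, J. Rasmussen, V. Shende, *The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link*, Geom. Topol. 22 (2018).
- [W] S. Wilcox, *Supports of representations of the rational Cherednik algebra of type A*, arXiv:1012.2585.
- [Y] Z. Yun, *Orbital integrals and Dedekind zeta functions*, arXiv:1303.2420.
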